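# Time-uniform martingale concentration in an arbitrary norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much worse a martingale can concentrate than a sum of independent vectors in a $d$-dimensional normed space. For every norm on $\mathbb R^d$, a conditionally symmetric martingale is bounded, uniformly over time, by $Cd^{1/4}\sqrt{\log 2d}$ times the Rademacher average of its own increments. Classical arguments give $\sqrt d$. We also show that a factor $d^{1/4}$ is necessary, and that the exponent $1/4$ cannot be lowered even for spaces of type 2, where independent sums obey dimension-free bounds. The upper bound comes from a new nonnegative supermartingale built from geometric means of positive definite kernels. It yields self-normalized line-crossing inequalities with prefactor $2e^{\sqrt d}$, the optimal exponent in the Burkholder–Davis–Gundy inequality for conditionally symmetric martingales, the optimal exponent relating martingale type 2 to Rademacher type 2, and an anytime bound for least squares with adaptively chosen covariates.

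## 1 Introduction

Tail bounds for independent sums often extend to martingales, uniformly over time, at no cost. Howard, Ramdas, McAuliffe and Sekhon (2020) derive such extensions for scalars, matrices and smooth Banach spaces from a single supermartingale condition. Each verification of that condition uses special structure of the norm. They name the size of the prefactor, and norms that are not smooth, as directions for further work. We ask what is true when the norm has no special structure.

Throughout, $\|\cdot\|$ is a norm on $\mathbb R^d$, $B^*$ is its dual unit ball, and $|\cdot|$ is the Euclidean norm. The letters $c,C$ denote positive universal constants. Processes start at zero, and $\Delta Y_t=Y_t-Y_{t-1}$. An adapted process is *conditionally symmetric* if $\Delta Y_t$ and $-\Delta Y_t$ have the same law given $\mathcal F_{t-1}$.

**Example 1.** Let $(Y_t)$ be conditionally symmetric and let $a,b>0$. The first three bounds appear in line-crossing form in Howard et al. (2020).

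(a) In the scalar case (de la Peña, 1999),
$$\mathbb P\Big(\exists t:|Y_t|\ge a+b\sum_{i\le t}\Delta Y_i^2\Big)\le 2e^{-2ab}.$$

(b) For $n\times n$ Hermitian matrices,
$$\mathbb P\Big(\exists t:\|Y_t\|_{\rm op}\ge a+b\Big\|\sum_{i\le t}\Delta Y_i^2\Big\|_{\rm op}\Big)\le 2ne^{-2ab}.$$

(c) A norm is $(2,D)$-smooth if $\|x+z\|^2+\|x-z\|^2\le2\|x\|^2+2D^2\|z\|^2$ for all $x,z$. For such a norm, if $\|\Delta Y_t\|\le1$ (Pinelis, 1994),
$$\mathbb P(\exists t:\|Y_t\|\ge a+bt)\le 2e^{-2ab/D^2}.$$

(d) For an arbitrary norm, a union bound over a $1/2$-net of $B^*$ gives
$$\mathbb P\Big(\exists t:\|Y_t\|\ge a+b\sup_{\theta\in B^*}\sum_{i\le t}\langle\theta,\Delta Y_i\rangle^2\Big)\le 5^de^{-ab/2}.$$

To compare a martingale with an independent sum, freeze its increments and give them fresh independent signs $\varepsilon_i$:
$$R_t=\mathbb E_\varepsilon\Big\|\sum_{i\le t}\varepsilon_i\Delta Y_i\Big\|,\qquad R_\infty=\sup_tR_t. \tag{1.1}$$
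For independent symmetric increments, $\mathbb E\|Y_t\|=\mathbb ER_t$ in every norm. Let $\mathsf D(d)$ be the least constant such that
$$\mathbb E\sup_t\|Y_t\|\le \mathsf D(d)\,\mathbb ER_\infty$$
for every norm on $\mathbb R^d$ and every conditionally symmetric process. Example 1(d), or John's theorem, leads to $\mathsf D(d)\le C\sqrt d$. We prove
$$\tfrac1{12}d^{1/4}\le \mathsf D(d)\le Cd^{1/4}\sqrt{\log 2d}. \tag{1.2}$$
Table 1 summarizes this and two companion results.

| Worst case over norms on $\mathbb R^d$ | Earlier results known to us | This paper |
|---|---|---|
| Decoupling constant $\mathsf D(d)$ | between $\sqrt{\log d}$ and $\sqrt d$ | between $d^{1/4}$ and $d^{1/4}\sqrt{\log d}$ |
| Logarithm of the prefactor, with time measured by $R_t^2\log d$ | at most $d$ | $\sqrt d$, optimal up to logarithms |
| Martingale type 2 constant, for bounded type 2 constant | examples logarithmic in $d$ | examples of order $d^{1/4-\epsilon}$; exponent $1/4$ optimal |

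*Table 1. Orders of magnitude, ignoring constants.*

### 1.1 Paper organization

Section 2 states the master theorem and the matching lower bounds, and proves the master theorem from one matrix inequality. Section 3 gives applications. Section 4 discusses sharpness and open questions. The remaining proofs are in Section 5.

### 1.2 Historical context

Comparing a martingale with a conditionally independent sum is the subject of decoupling theory (de la Peña and Giné, 1999). Dimension-free comparisons hold in UMD spaces (Burkholder, 1981; McConnell, 1989). Garling (1990) introduced the one-sided inequalities with random signs. Cox and Veraar (2011) and Cox and Geiss (2021) relate them to stochastic integration and study their constants. The standard binary tree in $\ell_\infty^d$ gives $\mathsf D(d)\ge c\sqrt{\log d}$. Polynomial growth in the dimension is known for the larger UMD constant (Bourgain, 1983; Qiu, 2012). Foster, Rakhlin and Sridharan (2017) connect the one-sided inequalities with regret bounds in online learning.

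Pisier (1975) showed that martingale type 2 is equivalent to having a 2-smooth renorming. James (1978) constructed a nonreflexive space of type 2, so the two notions of type differ. Pisier and Xu (1987) gave simpler examples. In these examples a martingale with $n$ steps occupies exponentially many dimensions. Our construction starts from a Pisier–Xu norm and reduces the dimension to about $n^2$ while preserving type 2.

Recent refinements of vector and matrix martingale inequalities, such as Janz (2026), Martinez-Taboada and Ramdas (2026) and Tropp (2026), concern Hilbert or operator norms.

Our upper bound borrows two ideas. Applying John's theorem to polynomials of high degree, rather than to linear functions, follows Barvinok (2003). Lemma 1 is a matrix form of the two-point reverse hypercontractive inequality of Borell (1982). Related matrix inequalities appear in Ball, Carlen and Lieb (1994) and Beigi, Datta and Rouzé (2020).

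## 2 Main results

### 2.1 The Rademacher average as intrinsic time

We use the following case of the sub-$\psi$ condition of Howard et al. (2020).

**Definition 1.** A real process $(S_t)$ is *$l_0$-sub-Gaussian with variance process $(V_t)$* if, for every $\lambda\ge0$, the process $\exp\{\lambda S_t-\lambda^2V_t/2\}$ is dominated by a supermartingale with initial value at most $l_0$.

Ville's inequality states that a nonnegative supermartingale with $L_0\le l_0$ satisfies $\mathbb P(\exists t:L_t\ge x)\le l_0/x$. Taking $\lambda=2b$ in Definition 1 therefore gives $\mathbb P(\exists t:S_t\ge a+bV_t)\le l_0e^{-2ab}$.

Alongside $R_t$, define
$$v_t(\theta)=\sum_{i\le t}\langle\theta,\Delta Y_i\rangle^2,\qquad \sigma_t^2=\sup_{\theta\in B^*}v_t(\theta).$$
All three quantities depend only on the observed increments. By Jensen's inequality, deleting terms from the sum in (1.1) cannot increase it, so $R_t$ is nondecreasing. Khintchine's inequality with the best constant (Szarek, 1976) gives $\sigma_t^2\le2R_t^2$.

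### 2.2 The master theorem and its converse

Set
$$\kappa=3\sqrt{2+\log d}.$$

**Theorem 1.** *Let $\|\cdot\|$ be any norm on $\mathbb R^d$ and let $(Y_t)$ be conditionally symmetric. No moments are assumed.*

*(a) Fix $\lambda,u>0$. With probability at least $1-2e^{-u}$, for all $t\in\mathbb N$, $\theta\in B^*$ and $r\ge2$,*
$$\frac\lambda\kappa\langle\theta,Y_t\rangle\le\lambda^2v_t(\theta)+8r\lambda R_t+\frac d{r^2}+u.$$

*(b) The process $(\|Y_t\|)$ is $2e^{\sqrt d}$-sub-Gaussian with variance process $C\kappa^2R_t^2$. In particular, for all $a,b>0$,*
$$\mathbb P\big(\exists t:\|Y_t\|\ge a+bR_t^2\big)\le2\exp\{\sqrt d-c\,ab/\kappa^2\}.$$

*(c) Fix $m,\sigma,u>0$. With probability at least $1-2e^{-u}$, at every time $t$ with $R_t\le m$ and $\sigma_t\le\sigma$,*
$$\|Y_t\|\le\kappa\big(10\,d^{1/4}\sqrt{m\sigma}+16m+2\sigma\sqrt u\big).$$

For the converse, call $(Y_t)$ *dyadic* if $\Delta Y_t=\omega_tz_t$, where the $\omega_t$ are independent signs and $z_t$ is a function of $\omega_1,\dots,\omega_{t-1}$. Dyadic martingales are conditionally symmetric. The *type 2 constant* $T_2$ of the norm is the least number such that
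$$\mathbb E\Big\|\sum_i\varepsilon_ix_i\Big\|^2\le T_2^2\sum_i\|x_i\|^2$$
for every finite sequence $(x_i)$.

**Theorem 2.** *Let $d\ge1$.*

*(a) There are a norm on $\mathbb R^d$ and a nonzero dyadic martingale $(Y_t)_{t\le n}$ with $\mathbb E\|Y_n\|\ge\frac1{12}d^{1/4}\,\mathbb ER_n$.*

*(b) For every $p\ge4$ there are a norm on $\mathbb R^d$ with $T_2\le Cp^{3/2}$, an integer $n\ge c\,p^{-1/2}d^{1/2-5/p}$, and a dyadic martingale such that, on every path,*
$$\|\Delta Y_t\|\le1\ \text{ for all }t\le n,\qquad\|Y_n\|\ge cn.$$

In the space of part (b), independent sums of unit vectors grow like $\sqrt t$. A martingale can nevertheless move at linear speed for almost $\sqrt d$ steps. We prove Theorem 2 in Sections 5.4–5.6.

### 2.3 Proof of Theorem 1

Put
$$s=1-\frac1{2+\log d},\qquad\eta=\frac{\sqrt{1-s}}3=\frac1\kappa.$$
Then $1/2\le s<1$ and $d^{1-s}\le e$. We need three standard facts about real symmetric matrices (Araki, 1990; Bhatia, 1997, 2007).

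**Fact 1.** Let $A,B\succeq0$.

(i) (Araki–Lieb–Thirring) $\operatorname{tr}(A^sB^s)\le\operatorname{tr}(B^{1/2}AB^{1/2})^s$.

(ii) (Rotfel'd) $\operatorname{tr}(A+B)^s\le\operatorname{tr}A^s+\operatorname{tr}B^s$.

(iii) If $A,B\succ0$, the equation $ZA^{-1}Z=B$ has a unique solution $Z\succ0$, the geometric mean $A\#B$. It is continuous and symmetric in $A,B$. For invertible $W$, it satisfies $(WAW^\top)\#(WBW^\top)=W(A\#B)W^\top$.

We also need the following inequality, proved in Section 5.1.

**Lemma 1.** *Let $A_+,A_-\succeq0$ and $A(x)=\frac{1+x}2A_++\frac{1-x}2A_-$. Then*
$$\tfrac12\big(\operatorname{tr}A_+^s+\operatorname{tr}A_-^s\big)\le\operatorname{tr}\big[A(\eta)^{s/2}A(-\eta)^{s/2}\big].$$

Fix $\lambda>0$ and a finite set $K\subset B^*$. A *kernel* is a positive definite matrix indexed by $K$. For a kernel $k$ and a nonnegative diagonal matrix $\mu$, define
$$\tau(k,\mu)=\operatorname{tr}(\mu^{1/2}k\mu^{1/2})^s,\qquad\mathcal L(k)=\max_{\operatorname{tr}\mu=1}\tau(k,\mu).$$
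Thus $\tau(k,\mu)$ is the sum of the $s$th powers of the eigenvalues of $k\mu$. For positive diagonal $D$ we have $\tau(DkD,\mu)=\tau(k,D^2\mu)$. Taking $\mu$ to be a point mass shows that $\mathcal L(k)\ge k(\theta,\theta)^s$ for every $\theta\in K$.

For a diagonal matrix $X$, set
$$k^X=(e^Xke^X)\,\#\,(e^{-X}ke^{-X}).$$
By Fact 1(iii), $k^{-X}=k^X$, and $(WkW)^X=Wk^XW$ for positive diagonal $W$.

**Lemma 2 (one step).** *For every kernel $k$ and diagonal matrix $X$,*
$$\frac12\sum_\pm\mathcal L\big(e^{\pm\eta X-X^2}k^Xe^{\pm\eta X-X^2}\big)\le\mathcal L(k). \tag{2.1}$$
*Moreover, the norm $|f|_k=(f^\top k^{-1}f)^{1/2}$ on $\mathbb R^K$ satisfies*
$$|f|_{k^X}^2\le|e^Xf|_k\,|e^{-X}f|_k. \tag{2.2}$$

*Proof.* Write $Z=k^X$. By the equation defining the geometric mean, there is $P\succ0$ with
$$e^{-X}ke^{-X}=Z^{1/2}PZ^{1/2},\qquad e^Xke^X=Z^{1/2}P^{-1}Z^{1/2}.$$
With $g=Z^{-1/2}f$, inequality (2.2) is the Cauchy–Schwarz inequality $|g|^2\le|P^{-1/2}g|\,|P^{1/2}g|$.

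For (2.1), let $\pi_\pm$ attain the two maxima on the left. Put
$$\mu_\pm=e^{\pm2\eta X-2X^2}\pi_\pm,\qquad\mu(x)=\tfrac{1+x}2\mu_++\tfrac{1-x}2\mu_-,\qquad A_\pm=Z^{1/2}\mu_\pm Z^{1/2}.$$
The left side of (2.1) equals $\frac12(\operatorname{tr}A_+^s+\operatorname{tr}A_-^s)$. Apply Lemma 1, then Cauchy–Schwarz in the Hilbert–Schmidt inner product, then Fact 1(i):
$$\begin{aligned}
\tfrac12(\operatorname{tr}A_+^s+\operatorname{tr}A_-^s)
&\le\big\langle P^{s/2}A(\eta)^{s/2},\,P^{-s/2}A(-\eta)^{s/2}\big\rangle_{\rm HS}\\
&\le\big(\operatorname{tr}[P^sA(\eta)^s]\;\operatorname{tr}[P^{-s}A(-\eta)^s]\big)^{1/2}\\
&\le\big(\tau(k,e^{-2X}\mu(\eta))\;\tau(k,e^{2X}\mu(-\eta))\big)^{1/2}.
\end{aligned}$$
The last expression is at most $\mathcal L(k)(m_1m_2)^{s/2}$, where $m_1=\operatorname{tr}[e^{-2X}\mu(\eta)]$ and $m_2=\operatorname{tr}[e^{2X}\mu(-\eta)]$.

Hoeffding's lemma gives $\frac{1+\eta}2e^{-2x}+\frac{1-\eta}2e^{2x}\le e^{-2\eta x+2x^2}$ for all real $x$. Collecting the coefficients of $\mu_+$ and $\mu_-$,
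$$m_1+m_2\le\operatorname{tr}[\mu_+e^{-2\eta X+2X^2}]+\operatorname{tr}[\mu_-e^{2\eta X+2X^2}]=2.$$
Hence $m_1m_2\le1$. ∎

For $x\in\mathbb R^d$, define $\phi_x\in\mathbb R^K$ by $\phi_x(\theta)=e^{\lambda\langle\theta,x\rangle}$.

**Lemma 3 (initial kernel).** *There is a kernel $k_0$ with $\mathcal L(k_0)\le2$ such that, for all $x\in\mathbb R^d$ and $r\ge2$,*
$$\log|\phi_x|_{k_0}\le8r\lambda\|x\|+d/r^2.$$

*Proof.* Let $E_j\subset\mathbb R^K$ consist of the restrictions of homogeneous polynomials of degree $j$. Its dimension satisfies $n_j\le\binom{d+j-1}j\le d^j$. By John's theorem, $E_j$ carries a Euclidean norm $N_j$ with
$$\|f\|_\infty\le N_j(f)\le\sqrt{n_j}\,\|f\|_\infty.$$
Let $c_j=\sum_if_if_i^\top$, where $(f_i)$ is an $N_j$-orthonormal basis of $E_j$. Then $c_j$ has rank $n_j$, its diagonal entries are at most one, and $ff^\top\preceq N_j(f)^2c_j$ for $f\in E_j$. Define
$$k_0=\sum_{j\ge0}e^{-4j}c_j.$$
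This matrix is positive definite because polynomials span $\mathbb R^K$.

If $\operatorname{tr}\mu=1$, then $\mu^{1/2}c_j\mu^{1/2}$ has trace at most one and rank at most $n_j$. So the trace of its $s$th power is at most $n_j^{1-s}\le e^j$. Fact 1(ii) gives $\mathcal L(k_0)\le\sum_je^{-4js}e^j\le2$.

For $f\in E_j$ we have $ff^\top\preceq e^{4j}n_j\|f\|_\infty^2k_0$, which means $|f|_{k_0}\le e^{2j}\sqrt{n_j}\|f\|_\infty$. Also,
$$n_jr^{-2j}\le\sum_{i\ge0}\tbinom{d+i-1}ir^{-2i}=(1-r^{-2})^{-d}\le e^{2d/r^2}.$$
Expanding the exponential,
$$|\phi_x|_{k_0}\le\sum_{j\ge0}e^{2j}r^je^{d/r^2}\frac{(\lambda\|x\|)^j}{j!}=\exp\{e^2r\lambda\|x\|+d/r^2\}.\qquad∎$$

We now construct the supermartingale. Let $X_t$ and $W_t$ be the diagonal matrices with entries
$$X_t(\theta)=\lambda\langle\theta,\Delta Y_t\rangle,\qquad W_t(\theta)=\exp\{\eta\lambda\langle\theta,Y_t\rangle-\lambda^2v_t(\theta)\}.$$
Define
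$$k_t=(k_{t-1})^{X_t},\qquad L_t=\mathcal L(W_tk_tW_t)^{1/(2s)}.$$
With $k=W_{t-1}k_{t-1}W_{t-1}$, we have
$$W_tk_tW_t=e^{\eta X_t-X_t^2}\,k^{X_t}\,e^{\eta X_t-X_t^2}.$$
Conditional symmetry and (2.1) show that $\mathcal L(W_tk_tW_t)$ is a supermartingale. Since $2s\ge1$, Jensen's inequality shows that $(L_t)$ is also a supermartingale, and $L_0\le2$.

Next we bound $L_t$ from below. Since $e^{\pm X_t}\phi_x=\phi_{x\pm\Delta Y_t}$, inequality (2.2) reads
$$\log|\phi_x|_{k_t}\le\tfrac12\log|\phi_{x+\Delta Y_t}|_{k_{t-1}}+\tfrac12\log|\phi_{x-\Delta Y_t}|_{k_{t-1}}.$$
This holds on every path and for every $x$. Iterating and applying Lemma 3,
$$\log|\phi_0|_{k_t}\le\mathbb E_\varepsilon\log\big|\phi_{\sum_{i\le t}\varepsilon_i\Delta Y_i}\big|_{k_0}\le8r\lambda R_t+d/r^2. \tag{2.3}$$
By Cauchy–Schwarz, $1=\phi_0(\theta)\le k_t(\theta,\theta)^{1/2}|\phi_0|_{k_t}$. We also have $L_t\ge W_t(\theta)k_t(\theta,\theta)^{1/2}$. Therefore, for all $t$, $\theta\in K$ and $r\ge2$,
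$$L_t\ge\exp\Big\{\frac\lambda\kappa\langle\theta,Y_t\rangle-\lambda^2v_t(\theta)-8r\lambda R_t-\frac d{r^2}\Big\}. \tag{2.4}$$

*Part (a).* Ville's inequality and (2.4) prove the claim with $K$ in place of $B^*$. Let $K$ increase through finite sets whose union is dense in $B^*$. The failure events increase, and both sides of the inequality are continuous in $\theta$.

*Part (b).* Choose $K$ so that $\max_{\theta\in K}\langle\theta,x\rangle\ge\|x\|/2$ for all $x$, and take $r=2d^{1/4}$. Then $v_t(\theta)\le2R_t^2$ and $8r\lambda R_t\le128\lambda^2R_t^2+\sqrt d/2$. So (2.4) gives
$$\exp\{\lambda\|Y_t\|/(2\kappa)-130\lambda^2R_t^2\}\le e^{\sqrt d}L_t.$$
Replace $\lambda$ by $2\kappa\lambda$.

*Part (c).* Apply (a) with $r=\max\{2,d^{1/4}\sqrt{\sigma/m}\}$ and $\lambda=\sigma^{-1}\sqrt{d/r^2+u}$. At the times in question,
$$\|Y_t\|/\kappa\le8rm+2\sigma\sqrt{d/r^2+u},$$
which implies the stated bound. ∎

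### 2.4 Interpreting the theorem

The two halves of Lemma 2 use the same kernel update. Inequality (2.1) follows the actual signs of the increments and produces a supermartingale. Inequality (2.2) follows fresh signs along the realized path and produces $R_t$.

The geometric mean keeps the expectation in (2.3) outside the logarithm. If we used an exponential moment of the randomized sum there, Gaussian-type concentration would add a term of order $r^2\lambda^2\sigma_t^2$. Optimizing would then return the classical factor $\sqrt d$.

The exponent $1/4$ comes from a balance. For polynomials of degree $j\le d$, John's theorem costs about $\sqrt{d/j}$ per degree, and this factor multiplies $R_t$. Working at degree $j$ costs about $j$ in the logarithm of the prefactor, which contributes $\sqrt j\,\sigma_t$. When $\sigma_t$ and $R_t$ are comparable, the best choice is $j=\sqrt d$.

## 3 Applications of Theorem 1

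### 3.1 Decoupling and Burkholder–Davis–Gundy inequalities

**Corollary 1.** *Let $\|\cdot\|$ be any norm on $\mathbb R^d$ and let $p\ge1$.*

*(a) Every conditionally symmetric process satisfies*
$$\big(\mathbb E\sup_t\|Y_t\|^p\big)^{1/p}\le C\kappa\,(d^{1/4}+\sqrt p)\,(\mathbb ER_\infty^p)^{1/p}.$$

*(b) Let $Y_t=\int_0^tH\,dB$, where $B$ is a finite-dimensional Brownian motion and $H$ is predictable, with $V=\int_0^\infty HH^\top dt$ finite. The same bound holds with $R_\infty$ replaced by $\mathbb E_G\|V^{1/2}G\|$, where $G$ is an independent standard Gaussian vector.*

The proof is in Section 5.2. Together with Theorem 2(a), it establishes (1.2).

### 3.2 Martingales without symmetry

Let $(Y_t)$ be a square-integrable martingale, and let $P_t$ be the conditional law of $\Delta Y_t$ given $\mathcal F_{t-1}$. Define the predictable process
$$Q_t^2=\int\|x_1+\dots+x_t\|^2\,P_1(dx_1)\cdots P_t(dx_t).$$

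**Corollary 2.** *For every norm on $\mathbb R^d$, the process $(\|Y_t\|)$ is $2e^{\sqrt d}$-sub-Gaussian with variance process $C\kappa^2(R_t^2+Q_t^2)$.*

The proof is in Section 5.3. When $d=1$, $R_t^2$ is comparable to the quadratic variation and $Q_t^2$ is the conditional quadratic variation. Up to constants, Corollary 2 then recovers the general self-normalized condition in Section 3.2 of Howard et al. (2020).

### 3.3 Martingale type and smooth renorming

The *martingale type 2 constant* $M_2$ is the least number such that $\mathbb E\|Y_n\|^2\le M_2^2\sum_{t\le n}\mathbb E\|\Delta Y_t\|^2$ for all martingales.

**Corollary 3.** *Every norm on $\mathbb R^d$ satisfies $M_2\le C\kappa d^{1/4}T_2$. Conversely, for every $d$ and $\epsilon\in(0,1/2)$, there is a norm on $\mathbb R^d$ with*
$$T_2\le C\epsilon^{-3/2},\qquad M_2\ge c\,\epsilon^{1/4}d^{1/4-\epsilon}.$$

The lower bound is Theorem 2(b) with $p=5/(2\epsilon)$. The upper bound is proved in Section 5.3. It involves only worst-case increments, and can also be approached by Gaussian smoothing in the manner of Duchi, Bartlett and Wainwright (2012). We regard the lower bound as the main content of this corollary.

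The example also limits the method of Example 1(c). Suppose $\|\cdot\|'$ is $(2,D)$-smooth and $\|\cdot\|\le\|\cdot\|'\le\gamma\|\cdot\|$. Applying smoothness at each step of the martingale in Theorem 2(b) gives $c^2n^2\le\gamma^2D^2n$. Every smooth renorming therefore loses a factor $\gamma D\ge c\sqrt n$, although independent sums obey a dimension-free bound.

### 3.4 Least squares with adaptive covariates

Suppose $y_t=\langle\theta^*,x_t\rangle+\xi_t$ with $\theta^*\in B^*$. The covariates $x_t$ are predictable, and the noise $\xi_t$ is conditionally symmetric with $|\xi_t|\le1$. Let $\hat\theta_t$ be a least squares estimator over $B^*$ based on the first $t$ observations. Put
$$e_t=\sum_{i\le t}\langle\hat\theta_t-\theta^*,x_i\rangle^2,\qquad\rho_t=\mathbb E_\varepsilon\Big\|\sum_{i\le t}\varepsilon_ix_i\Big\|.$$

**Corollary 4.** *With probability at least $1-2e^{-u}$, for all $t$,*
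$$e_t\le C\kappa^2\big((d\rho_t^2)^{1/3}+\rho_t+u\big).$$

*Proof.* Let $Y_t=\sum_{i\le t}\xi_ix_i$ and $\theta=(\hat\theta_t-\theta^*)/2\in B^*$. Optimality of $\hat\theta_t$ gives $\langle\theta,Y_t\rangle\ge e_t/4$. Since $|\xi_i|\le1$, we have $v_t(\theta)\le e_t/4$, and $R_t\le\rho_t$ by the contraction principle. Theorem 1(a) with $\lambda=1/(2\kappa)$ yields
$$e_t\le16\kappa^2(4r\rho_t+d/r^2+u).$$
Take $r=\max\{2,(d/\rho_t)^{1/3}\}$. If $\rho_t=0$, then $e_t=0$. ∎

If $\rho_t=O(\sqrt t)$, the average error $e_t/t$ becomes small after about $\sqrt d$ observations, up to logarithms. This delay can occur. In Theorem 2(b), take $x_t=z_t$, $\xi_t=\omega_t$ and $\theta^*=0$. The estimator maximizes $2\langle\theta,Y_n\rangle-\sum_t\langle\theta,x_t\rangle^2$. At $c$ times a norming functional of $Y_n$, this criterion is at least $c^2n$. At $\hat\theta_n$ it is at most $2\sqrt{ne_n}$. Hence $e_n/n\ge c^4/4$ on every path. With the same noise, every deterministic design in the unit ball has $\mathbb Ee_n/n\le2T_2/\sqrt n$.

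## 4 Discussion and extensions

### 4.1 How sharp is Theorem 1?

Take $p=4+\log d$ in Theorem 2(b). Then $n\ge c\sqrt{d/\log2d}$ and $R_n^2\le Cn\log^3 2d$. If $(\|Y_t\|)$ is $l_0$-sub-Gaussian with variance process $\gamma R_t^2$, taking expectations in Definition 1 and optimizing over $\lambda$ gives
$$\log l_0\ge\frac{c\sqrt d}{\gamma\log^{7/2}2d}.$$
So the exponent in the prefactor of Theorem 1(b) is optimal, even if the variance process is enlarged by a power of $\log d$.

The term $d^{1/4}\sqrt{m\sigma}$ in Theorem 1(c) is also optimal up to logarithms. For $1\le k\le d$, take the $\ell_1$-sum of $k$ copies of the example in dimension $\lfloor d/k\rfloor$, and run the $k$ martingales one after another. At the final time, $\|Y\|\ge ckn$, while $m=kT_2\sqrt n$ and $\sigma=\sqrt{kn}$ are valid bounds. Up to logarithms, $n=\sqrt{d/k}$, $m/\sigma=\sqrt k$ and $d^{1/4}\sqrt{m\sigma}=kn$.

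### 4.2 Future work

**The logarithm.** We have not closed the gap of $\sqrt{\log d}$ in (1.2). In our proof it comes from the requirement $d^{1-s}\le e$.

**One variance term.** Corollary 2 uses both $R_t$ and $Q_t$. We have not determined the optimal exponent for general martingales when only one of them is allowed.

**Computation.** The boundaries in Theorem 1 can be approximated by simulating random signs. The supermartingale itself is indexed by a net of exponential size. An efficiently computable substitute would be useful in online learning.

## 5 Proofs

### 5.1 Proof of Lemma 1

By continuity, assume $A_\pm\succ0$. Write $B=(A_+-A_-)/2$, so that $A(x)=A(0)+xB$. Let $f(x)=\operatorname{tr}A(x)^s$ and $h=-f''$.

Work in an eigenbasis of $A(x)$, with eigenvalues $a_i$, and put $a_{ij}(y)=ya_i+(1-y)a_j$. The divided-difference formula for derivatives of matrix functions gives
$$h(x)=s(1-s)\sum_{i,j}B_{ij}^2\int_0^1a_{ij}(y)^{s-2}dy,$$
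$$\Big\|\frac d{dx}A(x)^{s/2}\Big\|_{\rm HS}^2=\frac{s^2}4\sum_{i,j}B_{ij}^2\Big(\int_0^1a_{ij}(y)^{s/2-1}dy\Big)^2.$$
By Cauchy–Schwarz,
$$\Big\|\frac d{dx}A(x)^{s/2}\Big\|_{\rm HS}^2\le\frac s{4(1-s)}\,h(x). \tag{5.1}$$

Next we compare $h(x)$ with $h(0)$. The identity $a^{s-1}=\frac{\sin\pi s}\pi\int_0^\infty\frac{y^{s-1}}{a+y}dy$ gives
$$h(x)=\frac{s\sin\pi s}\pi\int_0^\infty y^{s-1}\operatorname{tr}\big[(A(x)+y)^{-1}B(A(x)+y)^{-1}B\big]dy.$$
The map $P\mapsto\operatorname{tr}(PBPB)$ is nondecreasing on positive semidefinite matrices. Since $\pm B\preceq A(0)$,
$$(1-|x|)(A(0)+y)\preceq A(x)+y\preceq(1+|x|)(A(0)+y).$$
Hence $h(x)\ge h(0)/4$ for $|x|\le1$, and $h(x)\le\frac94h(0)$ for $|x|\le1/3$.

The lower bound on $h$ gives
$$\tfrac12(f(1)+f(-1))\le f(0)-h(0)/8.$$
The upper bound on $h$, together with (5.1) and $\eta\le1/3$, gives
$$\begin{aligned}
\operatorname{tr}\big[A(\eta)^{s/2}A(-\eta)^{s/2}\big]
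&=\tfrac12(f(\eta)+f(-\eta))-\tfrac12\big\|A(\eta)^{s/2}-A(-\eta)^{s/2}\big\|_{\rm HS}^2\\
&\ge f(0)-\tfrac98\eta^2h(0)\Big(1+\frac s{1-s}\Big)\\
&=f(0)-h(0)/8.\qquad∎
\end{aligned}$$

### 5.2 Proof of Corollary 1

*Part (a).* By monotone convergence, we may fix a finite horizon $n$. Suppose first that $R_n\le m$ almost surely. Integrating the tail in Theorem 1(c), with $\sigma=\sqrt2m$, gives
$$\mathbb E\max_{t\le n}\|Y_t\|^{2p}\le(\Gamma m)^{2p},\qquad\Gamma=C\kappa(d^{1/4}+\sqrt p). \tag{5.2}$$

In general, enlarge $\mathcal F_{t-1}$ by the matrix $\Delta Y_t\Delta Y_t^\top$. The process remains conditionally symmetric, and $(R_t)$ becomes predictable. For $j\in\mathbb Z$, let
$$Z_j=\max_{t\le n}\Big\|\sum_{i\le t}\mathbf 1\{2^{j-1}<R_i\le2^j\}\Delta Y_i\Big\|.$$
Define $J$ by $2^{J-1}<R_n\le2^J$. Paths with $R_n=0$ contribute nothing, and on them we set $J=-\infty$.

The process defining $Z_j$ has Rademacher average at most $2^j$. It starts after the stopping time $\inf\{t:R_{t+1}>2^{j-1}\}$. Applying (5.2) conditionally on this time being less than $n$,
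$$\mathbb EZ_j^{2p}\le(\Gamma2^j)^{2p}\,\mathbb P(J\ge j).$$
On every path,
$$\max_t\|Y_t\|\le\sum_{j\le J}Z_j\le4\cdot2^{J/2}\sup_j2^{-j/2}Z_j.$$
By Cauchy–Schwarz,
$$\mathbb E\max_t\|Y_t\|^p\le4^p(\mathbb E2^{Jp})^{1/2}\Big(\Gamma^{2p}\sum_j2^{jp}\mathbb P(J\ge j)\Big)^{1/2}\le\sqrt2\,(4\Gamma)^p\,\mathbb E2^{Jp}.$$
Finally, $2^J\le2R_n$.

*Part (b).* Let $H$ be bounded and elementary. Sample $Y$ along partitions that refine the partition of $H$ and whose mesh tends to zero. The sampled processes are conditionally symmetric. In probability, $\sum\Delta Y\Delta Y^\top\to V$ and $\max|\Delta Y|\to0$.

By Lindeberg's theorem applied to the signs, the Rademacher averages converge in probability to $\mathbb E_G\|V^{1/2}G\|$. They are bounded in every $L_q$, so they converge in $L_p$. Part (a) and Fatou's lemma give the claim for such $H$. The general case follows by density, using the Euclidean Burkholder–Davis–Gundy inequality. ∎

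### 5.3 Proofs of Corollaries 2 and 3

On an extension of the probability space, draw $\Delta Y_t'$ from $P_t$ using a fresh independent uniform variable at each time. Given the joint past, $\Delta Y_t$ and $\Delta Y_t'$ are independent with law $P_t$. So $Y-Y'$ is conditionally symmetric, and $\mathbb E[Y_t-Y_t'\mid\mathcal F_t]=Y_t$.

Let $\bar R_t$ be the Rademacher average of $Y-Y'$. The triangle inequality and the symmetrization inequality for independent centered vectors give
$$\mathbb E[\bar R_t^2\mid\mathcal F_t]\le2R_t^2+8Q_t^2.$$
Apply Theorem 1(b) to $Y-Y'$ and take conditional expectations given $\mathcal F_t$. The dominating supermartingale becomes an $(\mathcal F_t)$-supermartingale, and Jensen's inequality yields Corollary 2.

For the upper bound in Corollary 3, Jensen's inequality and Corollary 1(a) give
$$\mathbb E\|Y_n\|^2\le C\kappa^2\sqrt d\;\mathbb E\bar R_n^2\le4C\kappa^2\sqrt d\;T_2^2\sum_{t\le n}\mathbb E\|\Delta Y_t\|^2.\qquad∎$$

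### 5.4 A random tree, and the proof of Theorem 2(a)

Fix $n\ge1$, and let $\mathcal N$ be the set of sign strings of length less than $n$. For $\omega\in\{\pm1\}^n$, write $\omega_{<t}=(\omega_1,\dots,\omega_{t-1})$ and
$$w_\omega=\sum_{t\le n}\omega_te_{\omega_{<t}}\in\mathbb R^{\mathcal N},$$
where $(e_v)$ is the standard basis. Then $|w_\omega|^2=n$. Let $U$ be a $d\times\mathcal N$ matrix with independent $N(0,1/d)$ entries and columns $u_v$. For each fixed $U$,
$$Y_t=\sum_{i\le t}\omega_iu_{\omega_{<i}} \tag{5.3}$$
is a dyadic martingale with $Y_n=Uw_\omega$.

For part (a), take $n=\lfloor\sqrt d\rfloor$ and
$$\|x\|=\max\big\{|x|,\ \max_{\omega'}|\langle Uw_{\omega'},x\rangle|\big\}.$$
Then $\|Y_n\|\ge|Uw_\omega|^2$, whose mean over $U$ is $n$.

The randomized sum is $Uy$, where $y=\sum_t\varepsilon_t\omega_te_{\omega_{<t}}$. We have
$$\|Uy\|\le|Uy|+\max_{\omega'}|\langle w_{\omega'},y\rangle|+\max_{\omega'}|w_{\omega'}^\top(U^\top U-I)y|.$$
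The first term has mean at most $\sqrt n$.

If $\omega'$ first differs from $\omega$ at time $t$, then $\langle w_{\omega'},y\rangle=\sum_{i<t}\varepsilon_i-\varepsilon_t$. If $\omega'=\omega$, it equals $\sum_{i\le n}\varepsilon_i$. By Doob's inequality, the second term has mean at most $2\sqrt n+1$.

For the third term we use the usual decoupling of Gaussian chaos. Let $\tilde U$ be an independent copy of $U$. By Jensen's inequality, replacing $I$ by $\tilde U^\top\tilde U$ can only increase the mean. By rotation invariance, $U^\top U-\tilde U^\top\tilde U$ has the law of $U^\top\tilde U+\tilde U^\top U$. Given $\tilde U$, each $\langle Uw_{\omega'},\tilde Uy\rangle$ is Gaussian with variance $n|\tilde Uy|^2/d$. So the third term has mean at most
$$\frac{2n}{\sqrt d}\sqrt{2(n+1)\log2}\le4\sqrt n.$$

Averaging over $U$, we have shown that $\mathbb E\|Y_n\|\ge n$ and $\mathbb ER_n\le8\sqrt n$. Hence some $U$ with nonzero columns satisfies $\mathbb E\|Y_n\|\ge(\sqrt n/8)\,\mathbb ER_n$. Finally, $\sqrt n/8\ge d^{1/4}/12$. ∎

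### 5.5 Two lemmas on type 2

Here we use the *Gaussian type constant*, defined like $T_2$ with independent standard Gaussians $g_i$ in place of signs. By Jensen's inequality, $T_2$ is at most $\sqrt{\pi/2}$ times this constant. We also use a standard consequence of Gaussian concentration. If each of $Z_1,\dots,Z_M$ is an $\ell$-Lipschitz function of a standard Gaussian vector, then
$$\mathbb E\max_iZ_i\le\max_i\mathbb EZ_i+\ell\sqrt{2\log M}. \tag{5.4}$$

For a real function $F$ on $\{0,1,\dots,N\}$ with $F(0)=0$, define
$$\delta_j(F)=2^{-j}\max\sum_{i=1}^{2^j}|F(b_i)-F(a_i)|,\qquad\|F\|_{[p]}^2=\sum_{j\ge0}4^{j/p}\delta_j(F)^2.$$
The maximum is over chains $a_1\le b_1\le a_2\le b_2\le\cdots$. Each $\delta_j$ is a norm, $\delta_{j+1}\le\delta_j$, and $\|F\|_\infty\le\delta_0(F)\le2\|F\|_\infty$.

The next lemma is a finite form of a theorem of Pisier and Xu (1987). We include a proof to obtain the dependence on $p$.

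**Lemma 4.** *For $p\ge4$, the Gaussian type constant of $\|\cdot\|_{[p]}$ is at most $Cp^{3/2}$, for every $N$.*

*Proof. Step 1: functions with few jumps.* Suppose each $F_i$ has at most $m\ge1$ jumps and $\|F_i\|_\infty\le\alpha_i$. Put $\alpha^2=\sum_i\alpha_i^2>0$ and $S=\sum_ig_iF_i$. We claim that, for $q\ge3$ and $l\ge0$,
$$\|\delta_l(S)\|_{L_2}\le C\sqrt q\,\alpha\,(m2^{-l})^{1/q}. \tag{5.5}$$

Let $\varphi(k)=\alpha^{-2}\sum_i\alpha_i^2\,\#\{\text{jumps of }F_i\text{ up to }k\}$. This function is nondecreasing with values in $[0,m]$, and
$$\mathbb ES(k)^2\le\alpha^2,\qquad\mathbb E(S(k)-S(k'))^2\le4\alpha^2|\varphi(k)-\varphi(k')|.$$
Let $\pi_r(k)$ be the least $k'$ with $\lfloor2^r\varphi(k')\rfloor=\lfloor2^r\varphi(k)\rfloor$. Then $S=\sum_{r\ge0}D_r$, where $D_0=S\circ\pi_0$ and $D_r=S\circ\pi_r-S\circ\pi_{r-1}$. Each $D_r$ is a step function on at most $2^{r+1}m$ intervals. Its values are centered Gaussians with variance at most $8\alpha^22^{-r}$.

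Consider a chain, and keep only the pairs $(a_i,b_i)$ whose points lie in different intervals. Their left endpoints lie in distinct intervals, and so do their right endpoints. By Hölder's inequality, $\delta_l(D_r)$ is therefore at most $2\cdot2^{-l/q}$ times the $\ell_q$ norm of the list of values of $D_r$. Hence
$$\|\delta_l(D_r)\|_{L_2}\le C\sqrt q\,\alpha\,2^{-r/2}(2^{r+1}m2^{-l})^{1/q}.$$
Summing over $r$ proves (5.5).

*Step 2: decomposition.* Given $F$, define $F^{(j)}$ by $F^{(j)}(0)=0$ and the following rule. Keep $F^{(j)}(k)=F^{(j)}(k-1)$ if this value is within $\delta_j(F)$ of $F(k)$. Otherwise set $F^{(j)}(k)=F(k)$.

Then $\|F-F^{(j)}\|_\infty\le\delta_j(F)$. By the definition of $\delta_j$, the function $F^{(j)}$ has fewer than $2^j$ jumps. In particular, $F^{(0)}=0$. Since $\delta_j(F)\to0$, we have $F^{(j)}=F$ for large $j$. So $F$ is the sum of the differences $F^{(j+1)}-F^{(j)}$. The $j$th difference has at most $2^{j+2}$ jumps and supremum norm at most $2\delta_j(F)$.

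*Step 3: summation.* For arbitrary $F_i$, put
$$S_j=\sum_ig_i\big(F_i^{(j+1)}-F_i^{(j)}\big),\qquad\beta_j^2=4^{j/p}\sum_i\delta_j(F_i)^2.$$
By (5.5),
$$2^{l/p}\|\delta_l(S_j)\|_{L_2}\le C\sqrt q\;2^{(l-j)(1/p-1/q)}\beta_j.$$
Take $q=3$ when $l\ge j$ and $q=2p$ when $l<j$. The resulting coefficients depend only on $l-j$, and their sum is at most $Cp^{3/2}$. The triangle inequality and Young's convolution inequality give
$$\mathbb E\Big\|\sum_ig_iF_i\Big\|_{[p]}^2\le Cp^3\sum_j\beta_j^2=Cp^3\sum_i\|F_i\|_{[p]}^2.\qquad∎$$

The second lemma shows that a truncation of a type 2 norm keeps type 2 on a random section, once a Euclidean term is added.

**Lemma 5.** *Let $\nu$ be a norm on $\mathbb R^{\mathcal N}$ with Gaussian type constant at most $T$, and let $G$ be a standard Gaussian vector in $\mathbb R^{\mathcal N}$. Suppose a seminorm $\nu_0$ and a number $\beta\ge1$ satisfy*
$$\nu_0(y)\le\nu(y)\le\nu_0(y)+\beta|y|/d,\qquad\mathbb E\nu_0(G)^2\le\beta^2d.$$
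*With probability at least $7/8$ over $U$, the norm $\|x\|=(|x|^2+\nu_0(U^\top x)^2)^{1/2}$ on $\mathbb R^d$ has Gaussian type constant at most $C\beta T$.*

*Proof.* The type inequality for $(x_i)$ depends only on $\sum_i(x_ix_i^\top,\|x_i\|^2)$. By Carathéodory's theorem for cones, it suffices to check sequences of length $M=d^2+1$.

On $(\mathbb R^{\mathcal N})^M$, define the seminorms
$$\Phi(\mathbf y)=\Big(\mathbb E\,\nu_0\big(\textstyle\sum_ig_iy_i\big)^2\Big)^{1/2},\qquad\Psi(\mathbf y)=T\Big(\sum_i\nu_0(y_i)^2\Big)^{1/2}.$$
The hypotheses give $\Phi\le\Psi+(\beta T/d)|\cdot|$. Define a third seminorm by
$$\Xi(\mathbf y)=\inf_{\mathbf z}\big\{(\Phi+\Psi)(\mathbf y-\mathbf z)+(\beta T/d)|\mathbf z|\big\}.$$
Clearly $\Xi\le\Phi+\Psi$ and $\Xi\le(\beta T/d)|\cdot|$. For every $\mathbf z$,
$$\Phi(\mathbf y)\le\Phi(\mathbf y-\mathbf z)+\Psi(\mathbf z)+\tfrac{\beta T}d|\mathbf z|\le\Psi(\mathbf y)+(\Phi+\Psi)(\mathbf y-\mathbf z)+\tfrac{\beta T}d|\mathbf z|.$$
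Thus $\Phi\le\Psi+\Xi$.

Fix $\mathbf x\in(\mathbb R^d)^M$ with $|\mathbf x|=1$, and write $U^\top\mathbf x=(U^\top x_i)_i$. For any $x$, the vector $U^\top x$ has the law of $|x|G/\sqrt d$. Hence $\mathbb E\Phi(U^\top\mathbf x)\le\beta$ and $\mathbb E\Psi(U^\top\mathbf x)\le\beta T$. Since $T\ge1$, we get $\mathbb E\,\Xi(U^\top\mathbf x)\le2\beta T$.

As a function of the standard Gaussian matrix $\sqrt d\,U$, the variable $\Xi(U^\top\mathbf x)$ is $\beta Td^{-3/2}$-Lipschitz. The unit sphere of $(\mathbb R^d)^M$ has a $1/2$-net of size at most $5^{Md}$. The supremum of a seminorm over the sphere is at most twice its maximum over the net. By (5.4),
$$\mathbb E\sup_{|\mathbf x|=1}\Xi(U^\top\mathbf x)\le2\Big(2\beta T+\beta Td^{-3/2}\sqrt{2Md\log5}\Big)\le10\beta T.$$
By Markov's inequality, with probability at least $7/8$,
$$\Phi(U^\top\mathbf x)\le\Psi(U^\top\mathbf x)+80\beta T|\mathbf x|\qquad\text{for all }\mathbf x.$$
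Together with $\mathbb E|\sum_ig_ix_i|^2=|\mathbf x|^2$, this is the required type inequality. ∎

### 5.6 Proof of Theorem 2(b)

Take $n=\lfloor p^{-1/2}d^{1/2-5/p}\rfloor\le\sqrt d$. If $n=0$, or if $d$ is below a universal constant, the Euclidean norm and a single step suffice. Otherwise, use the tree of Section 5.4.

Number the strings $\omega\in\{\pm1\}^n$ lexicographically as $1,\dots,2^n$, and set $w_0=0$. For $y\in\mathbb R^{\mathcal N}$, put $F_y(\omega)=\langle w_\omega,y\rangle$. Choose $J$ with $d^5\le2^J<2d^5$, and define
$$\nu(y)=\|F_y\|_{[p]},\qquad\nu_0(y)^2=\sum_{j\le J}4^{j/p}\delta_j(F_y)^2.$$
We record three estimates.

(i) The function $F_{e_v}$ is a Haar function, so its total variation is at most 4. Hence $\delta_j(F_{e_v})\le4\cdot2^{-j}$ and $\nu_0(e_v)\le5$. Also, $\nu_0(y)\ge\max_\omega|\langle w_\omega,y\rangle|$.

(ii) For a chain of $2^j$ pairs, consider $z=\sum_i\pm(w_{b_i}-w_{a_i})$. The variation bound in (i) gives $\|z\|_\infty\le4$, and clearly $\|z\|_1\le2^{j+1}n$. So $|z|^2\le8\cdot2^jn$, and
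$$4^{j/p}\delta_j(F_y)^2\le8n2^{-j/2}|y|^2.$$
Summing over all $j$, and separately over $j>J$, gives
$$\nu(y)\le6\sqrt n\,|y|,\qquad\nu(y)\le\nu_0(y)+5|y|/d.$$

(iii) The function $F_G$ takes $2^n$ Gaussian values of variance $n$, so $\mathbb E\|F_G\|_\infty^2\le Cn^2$. Hence
$$\mathbb E\nu_0(G)^2\le Cn^2\sum_{j\le J}4^{j/p}\le Cn^2p\,d^{10/p}\le Cd.$$

By (ii), (iii) and Lemmas 4 and 5, with probability at least $7/8$ the norm
$$\|x\|=\big(|x|^2+\nu_0(U^\top x)^2\big)^{1/2}$$
has $T_2\le Cp^{3/2}$.

It remains to bound the increments and the endpoint of (5.3). By concentration of chi-squared variables, with probability at least $1-2^{n+1}e^{-cd}\ge7/8$,
$$|u_v|\le2\ \text{ for all }v,\qquad|Uw_\omega|^2\ge n/4\ \text{ for all }\omega.$$
Write
$$U^\top u_v=|u_v|^2e_v+\frac{|u_v|}{\sqrt d}\,G^{(v)}.$$
Conditioning on $u_v$ shows that $G^{(v)}$ is a standard Gaussian vector with its $v$th coordinate set to zero. By Jensen's inequality, $\mathbb E\nu_0(G^{(v)})\le\mathbb E\nu_0(G)$. Estimates (ii), (iii) and (5.4) then give
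$$\mathbb E\max_v\nu_0(G^{(v)})\le C\sqrt d+6\sqrt n\sqrt{2n\log2}\le C\sqrt d.$$
So, with probability at least $7/8$, we have $\max_v\nu_0(G^{(v)})\le C\sqrt d$.

Fix $U$ for which all three events hold. By (i), $\|u_v\|\le C$ for every $v$. On every path,
$$\|Y_n\|\ge\nu_0(U^\top Uw_\omega)\ge\langle w_\omega,U^\top Uw_\omega\rangle=|Uw_\omega|^2\ge n/4.$$
Dividing the martingale by a universal constant completes the proof. ∎
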